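\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[Uniform area bounds]{Area bounds for stable nonlocal minimal surfaces, uniform up to the classical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an entire stable $s$-minimal surface in $\R^n$, smooth outside a set of zero $\cH^{n-2-s}$ measure, has area at most $C(n)R^{n-1}$ in every ball of radius $R$, with a constant that does not depend on $s\in[\frac12,1)$. This holds in every dimension, with no assumption on connectedness, topology, curvature or multiplicity.

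For sets that are stable only in a ball, the best constant diverges as $s\uparrow1$. We show that in every dimension it has order $(1-s)^{-1/2}$, the rate predicted by Cabr\'e, Cinti and Serra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cinti, Serra and Valdinoci \cite{CSV} discovered that a set which is stable for the fractional $s$-perimeter in a ball has bounded \emph{classical} perimeter in the half ball. Their constant diverges as $s\uparrow1$, and they raised the question of what remains of the estimate in this limit. Our main result says that, for entire surfaces, all of it remains.

\begin{thm}\label{main}
Let $n\ge3$ and $s\in[\frac12,1)$. Let $E\subset\R^n$ be stable for the $s$-perimeter in every ball, and assume that $\partial E$ is smooth outside a closed set $Z$ with $\cH^{n-2-s}(Z)=0$. Then
\[
\Per_{B_R(x)}(E)\le C\,R^{n-1}\qquad\text{for all $x\in\R^n$ and $R>0$,}
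\]
where $C$ depends only on $n$.
\end{thm}

The singular set may be empty, or be the vertex of a cone, or be any closed set of dimension at most $n-3$. For $n=2$ the only nontrivial entire stable sets are half-planes \cite{CSV}.

The theorem is false for $s=1$, because any number of parallel hyperplanes is a stable minimal hypersurface. It is also false if stability is assumed only in a ball. In that case we find the optimal constant.

\begin{thm}\label{local}
Let $n\ge2$ and $s\in[\frac12,1)$. If $E$ is stable for the $s$-perimeter in $B_{2R}$, then
\[
\Per_{B_R}(E)\le \frac{C(n)}{\sqrt{1-s}}\,R^{n-1}.
\]
\end{thm}

Let us compare these statements with earlier work. Cabr\'e, Cinti and Serra \cite{CCS1,CCS2} obtained the local estimate with the constant $C/(1-s)$. In \cite[Section 2.1]{CCS2} they observed that parallel slabs of width $C\sqrt{1-s}$ are stable in a unit cube, and they predicted that the exponent $-\frac12$ is the correct one. Further examples with this many sheets are built by De Gaspari, Dipierro, Savin and Valdinoci \cite{DDSV}, who note their optimality in dimensions $2$ and $3$. So Theorem \ref{local} is sharp. Its proof is a short refinement of \cite{CSV}.

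Theorem \ref{main} lies deeper. To our knowledge, bounds independent of $s$ were available only in low dimensions, as a consequence of classification theorems. For $s$ close to $1$, stable cones are flat in $\R^3$ by \cite{CCS1}, in $\R^4$ by Chan, Dipierro, Serra and Valdinoci \cite{CDSV}, and up to $\R^7$ by Dipierro, Serra, Tsiamis and Valdinoci \cite{DSTV}. The last paper also gives uniform curvature and area estimates for stable cones in $\R^8$. In higher dimensions there are cones with nonisolated singularities, such as cylinders over the Simons cone \cite{NP}, so no curvature estimate can hold. We use neither a classification theorem nor an $\eps$-regularity theorem.

Theorem \ref{main} is the nonlocal form of the universal area bound that \cite{CSV} singled out as the decisive step towards the stable Bernstein theorem, now proved up to $\R^7$ (see \cite{HLW} and its references). We do not claim such a bound for classical minimal hypersurfaces, and we do not classify stable $s$-minimal cones.

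\subsection{The framework}
For disjoint sets $A,B$ let $L_s(A,B)=\int_A\int_B|x-\bar x|^{-n-s}dx\,d\bar x$. Following \cite{CRS}, put
\[
P_{s,\Omega}(E)=L_s(E\cap\Omega,\R^n\setminus E)+L_s(E\setminus\Omega,\Omega\setminus E).
\]
As in \cite[Definition 1.6]{CSV}, $E$ is \emph{stable} in $\Omega$ if $P_{s,\Omega}(E)<\infty$ and, for the flow $\Psi_t$ of every $C^2$ vector field compactly supported in $\Omega$,
\[
\min\bigl\{P_{s,\Omega}(E\cup\Psi_t(E)),\,P_{s,\Omega}(E\cap\Psi_t(E))\bigr\}\ge P_{s,\Omega}(E)-o(t^2).
\]
By submodularity this gives $P_{s,\Omega}(\Psi_t(E))\ge P_{s,\Omega}(E)-o(t^2)$. So $E$ is stationary and has nonnegative second variation.

Throughout the paper $m=n-1$ and $\sigma=1-s$. The letters $C,c$ denote positive constants depending only on $n$, and further dependence is shown by a subscript.

\subsection{A consequence}
Entire stable surfaces form a compact family up to $s=1$, with no energy hypothesis.

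\begin{cor}\label{cor}
Every set as in Theorem \ref{main} satisfies $(1-s)P_{s,B_R}(E)\le CR^{n-s}$. If $E_j$ are such sets for exponents $s_j\uparrow1$, then along a subsequence $E_j$ converges in $L^1_{\rm loc}$, and $\partial E_j$ converges as a varifold to a stationary varifold whose mass in each ball of radius $R$ is at most $CR^{n-1}$.
\end{cor}

\subsection{The idea of the proof}
At large scales $E$ is close to a cone. Suppose that this cone has very many sheets. The gap between two neighbouring sheets is homogeneous of degree one. If the sheets were minimal, its logarithm would also be superharmonic, which is impossible. This is a form of Frankel's theorem \cite{Fr}.

The attraction between sheets can compensate for this only at distances of order $\sqrt\sigma$, and stability leaves room for only boundedly many sheets at such distances. The difficulty is that sheets may be joined by necks and may have singularities, while their number is not under control.

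We first replace $\partial E$ by a smooth hypersurface whose mean curvature has average $O(\sqrt\sigma)$. Its curvature is estimated by an integration by parts in the spirit of Hutchinson \cite{Hu}. We then show that the necks can be cut out at a small cost. For this we use a nonlocal version of the truncated tilt function of Schoen and Simon \cite{SS} and Bellettini \cite{Be}. Finally we prove the Frankel inequality by summing over pairs of points on a line, a doubling of variables reminiscent of Kru\v zkov \cite{Kr}.

The paper is organized as follows:
\begin{itemize}
\item Section \ref{s2} proves Theorem \ref{local};
\item Section \ref{s3} collects preliminary results;
\item Section \ref{s4} constructs the smooth hypersurface;
\item Section \ref{s5} removes the necks;
\item Section \ref{s6} proves Theorem \ref{main} and Corollary \ref{cor}.
\end{itemize}

\section{Proof of Theorem \ref{local}}\label{s2}

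By \cite[Theorem 1.7]{CSV}, a stable set has locally finite perimeter. Let $E$ be stable in $B_6$ and let $v$ be a unit vector. Lemmas 2.1 and 2.4 of \cite{CSV} give $t_j\to0$ such that $E_j=E+t_jv$ satisfies
\[
\limsup_j\,t_j^{-2}L_s\bigl((E_j\setminus E)\cap B_{3/2},(E\setminus E_j)\cap B_{3/2}\bigr)\le CP_{s,B_4}(E).
\]
Since $\int_{B_4}|\chi_E(x+z)-\chi_E(x)|\,dx\le|z|\Per_{B_5}(E)$ for $|z|\le1$, we also have
\begin{equation}\label{interp}
P_{s,B_4}(E)\le C\sigma^{-1}\bigl(1+\Per_{B_5}(E)\bigr).
\end{equation}

Take a grid of open cubes $Q$ of side $\delta=\sqrt\sigma/(2\sqrt n)$ whose faces carry no perimeter, and keep the cubes that meet $B_1$. Put $\Phi_\pm(Q)=(\partial_v\chi_E)_\pm(Q)$. The kernel is at least $c\delta^{-n-s}$ on $Q\times Q$, so lower semicontinuity gives
\[
\sum_Q\Phi_+(Q)\Phi_-(Q)\le C\delta^{n+s}P_{s,B_4}(E).
\]
The divergence theorem gives $|\Phi_+-\Phi_-|\le C\delta^m$, hence $\Phi_++\Phi_-\le C\delta^m+2\sqrt{\Phi_+\Phi_-}$. We sum over the at most $C\delta^{-n}$ cubes and over the coordinate directions. Using Cauchy--Schwarz and $\delta^s\le C\sqrt\sigma$, we get for every $\theta\in(0,1)$
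\[
\Per_{B_1}(E)\le C\delta^{-1}+C\bigl(\delta^sP_{s,B_4}(E)\bigr)^{1/2}\le C_\theta\,\sigma^{-1/2}+\theta\Per_{B_5}(E).
\]
By scaling and covering, $r^{-m}\Per_{B_{r/4}(x)}(E)\le C_\theta\sigma^{-1/2}+C\theta\, r^{-m}\Per_{B_r(x)}(E)$ whenever $E$ is stable in $B_r(x)$. For small $\theta$, L.~Simon's covering lemma \cite[Lemma 3.1]{CSV} removes the last term. One more covering finishes the proof.\qed

\section{Preliminary results}\label{s3}

From now on $E$ is as in Theorem \ref{main}. Let $\Sigma=\partial E\setminus Z$, which we assume to be nonempty. Let $\nu$ be its outer normal and $\mu$ its area measure. By Theorem \ref{local},
\begin{equation}\label{Lambda}
\Lambda:=\sup_{x,r}r^{-m}\mu(B_r(x))\le C\sigma^{-1/2}.
\end{equation}
We must show that $\Lambda\le C$. By \eqref{Lambda} we may assume that $\sigma$ is smaller than a dimensional constant, which will be decreased finitely many times. We often use that $\ell^{-\sigma}\le C$ for $\ell\ge\sigma^{20}$.

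A bar denotes evaluation at the integration variable $\bar x$, and $K=\sigma|x-\bar x|^{-n-s}$. Let $u=\frac12-\chi_E$, so that $\nabla u=\nu\mu$. For $x\in\Sigma$, $\ell>0$ and a unit vector $\xi$, define $u_x(\bar x)=\frac12\sgn((\bar x-x)\cdot\nu(x))$ and
\begin{align*}
q(x)^2&=\int|\nu-\bar\nu|^2K\,d\bar\mu,&
q_\xi(x)^2&=\int|\xi\cdot(\nu-\bar\nu)|^2K\,d\bar\mu,\\
T_\ell(x)&=\int_{B_\ell(x)}\frac{|\nu-\bar\nu|^2}{|x-\bar x|^m}\,d\bar\mu,&
D_\ell(x)&=\int_{S^{n-1}}|u-u_x|(x+\ell\omega)\,d\omega .
\end{align*}
Clearly
\begin{equation}\label{Tq}
T_\ell\le\sigma^{-1}\ell^{1+s}q^2 .
\end{equation}

We use the first and second variation formulas of \cite{DdPW,FFMMM}. The Euler--Lagrange equation and its derivative along $\Sigma$ read
\begin{equation}\label{EL}
\int(\bar u-\bar u_x)K\,d\bar x=0,\qquad {\rm p.v.}\!\int(\bar\nu-\nu)K\,d\bar\mu=-\tfrac12q^2\nu .
\end{equation}
For Lipschitz functions $\phi$ with compact support in $\Sigma$, stability gives
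\begin{equation}\label{stab}
\int q^2\phi^2\,d\mu\le\iint(\phi-\bar\phi)^2K\,d\mu\,d\bar\mu .
\end{equation}
Finally, since $\nu\mu$ is a gradient, for constant vectors $V,V'$ and $\zeta\in C^1_c(\R^n)$ we have
\begin{equation}\label{curl}
\int\bigl[(\nu\cdot V)\partial_{V'}\zeta-(\nu\cdot V')\partial_V\zeta\bigr]d\mu=0 .
\end{equation}

\begin{lem}\label{flat}
Let $x\in\Sigma$, $\ell>0$, and $\Pi=x+\nu(x)^\perp$.
\begin{enumerate}
\item[(a)] $D_\ell\le\int_{B_\ell(x)}|\nu-\bar\nu||x-\bar x|^{-m}d\bar\mu$, and $\int_{B_\ell(x)}|u-u_x|\le C\ell^n\sqrt{T_\ell}$. Also $D_\ell\le C\sqrt{T_\ell}$.
\item[(b)] If $F\in C^1_c(B_\ell(x))$ and $|F|+\ell|\nabla F|\le1$, then
\[
\Bigl|\int F\,d\mu-\int_\Pi F\Bigr|\le C\ell^m\bigl(T_\ell+\sqrt{T_\ell}\bigr).
\]
The square root can be omitted if $F$ vanishes within distance $\ell/20$ of $\Pi$.
\item[(c)] $\mu(B_{\ell/2}(x))\le C\ell^m(1+T_\ell)$. If $T_\ell\le c$, then $\mu(B_{\ell/4}(x))\ge c\ell^m$.
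\end{enumerate}
\end{lem}

\begin{proof}
Almost every ray from $x$ avoids $Z$. If $u\ne u_x$ at $x+\ell\omega$, the ray meets $\Sigma$ at a point $\bar x\in B_\ell(x)$ where $(\omega\cdot\nu)(\omega\cdot\bar\nu)\le0$. At this point $|\omega\cdot\nu|+|\omega\cdot\bar\nu|\le|\nu-\bar\nu|$. The radial projection of $\Sigma$ has Jacobian $|\omega\cdot\bar\nu||x-\bar x|^{-m}$. So the area formula gives the first claim, and also
\begin{equation}\label{height}
\int_{S^{n-1}}|u-u_x|(x+\ell\omega)\,|\omega\cdot\nu|\,d\omega\le T_\ell .
\end{equation}
Hence $D_\ell\le C\sqrt{T_\ell}$, and (a) follows. For (b), use (a) and \eqref{height} in the identity
\[
\int F\,d\mu-\int_\Pi F=\tfrac12\int\bar F\,|\nu-\bar\nu|^2d\bar\mu-\int(u-u_x)\,\partial_{\nu(x)}F .
\]
Part (c) follows from (b).
\end{proof}

\begin{lem}\label{energy}
Let $I_r(x)=\int\min\{|x-\bar x|^2,r^2\}K\,d\bar\mu$. For every ball of radius $r$,
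\[
I_r\le Cr^\sigma+C\sigma^2r^2q^2\quad\text{on }\Sigma,\qquad\int_{B_r}q^2\,d\mu\le C\Lambda r^{m-1-s}.
\]
\end{lem}

\begin{proof}
Summing over dyadic annuli with \eqref{Lambda} gives $I_r\le C\Lambda r^\sigma$. If $0\le\eta\le1$ is $r^{-1}$-Lipschitz and constant outside a ball $B_{2r}$, then
\begin{equation}\label{cut}
\iint(\eta-\bar\eta)^2K\le2r^{-2}\int_{B_{2r}}I_r\,d\mu\le C\Lambda^2r^{m-1-s}.
\end{equation}
Cover a compact part of $Z$ by balls with $\sum r_i^{m-1-s}$ small, and take the minimum of the corresponding cutoffs. This gives Lipschitz functions $\zeta_j$ vanishing near that part of $Z$, with
\begin{equation}\label{cap}
0\le\zeta_j\le1,\qquad\zeta_j\to1\ \text{on }\Sigma,\qquad\iint(\zeta_j-\bar\zeta_j)^2K\to0 .
\end{equation}
Thus \eqref{stab} holds for all Lipschitz $\phi$ with compact support in $\R^n$, and \eqref{cut} gives $\int_{B_r}q^2\le C\Lambda^2r^{m-1-s}$.

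Now estimate $I_r$ again. On annuli of radius $\ell\le\sigma r$ use Lemma \ref{flat}(c) and \eqref{Tq}. The remaining annuli contribute at most $C\sigma\Lambda r^\sigma\log(1/\sigma)\le Cr^\sigma$. This proves the first inequality. Inserting it in \eqref{cut} gives $\int_{B_r}q^2\le C(\Lambda+\sigma^2\Lambda^2)r^{m-1-s}$, which proves the second.
\end{proof}

Fix a smooth radial function $\varphi$ with integral one, positive in $B_1$ and zero outside. The next lemma allows us to use $q$ as if it were the length of the second fundamental form.

\begin{lem}\label{tilde}
There is $\tilde\nu\in C^1(\R^n;\R^n)$ with $|\tilde\nu|\le1$ such that, on $\Sigma$ and for every unit vector $\xi$,
\[
|\tilde\nu-\nu|\le\sigma^{20}q,\qquad|\nabla(\xi\cdot\tilde\nu)|\le Cq_\xi+\sigma^{20}q^2 .
\]
\end{lem}

\begin{proof}
Let $2c_0$ be the integral of $\varphi$ over a hyperplane through the origin. Choose a smooth function $\Theta$ with $\Theta(t)\ge\max\{t,c_0/2\}$ and $\Theta(t)=t$ for $t\ge c_0$. Put
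\[
\nu_\ell(p)=\frac{\ell^{-m}\int\varphi((p-\bar x)/\ell)\,\bar\nu\,d\bar\mu}{\Theta\bigl(\ell^{-m}\int\varphi((p-\bar x)/\ell)\,d\bar\mu\bigr)} .
\]
Let $x\in\Sigma$. If $T_{2\ell}(x)\le c$, then by Lemma \ref{flat} the function $\nu_\ell$ is a weighted average of $\nu$ near $x$, and
\[
|\nu_\ell-\nu|\le C\sqrt{T_{2\ell}},\qquad|\nabla(\xi\cdot\nu_\ell)|^2\le C\ell^{-m-2}\int_{B_\ell(x)}|\xi\cdot(\nu-\bar\nu)|^2d\bar\mu .
\]
If $T_{2\ell}(x)>c$, the first inequality is trivial and
\[
|\nabla\nu_\ell|\le C\ell^{-m-1}\mu(B_\ell(x))\le CT_{2\ell}/\ell\le C\sigma^{-1}\ell^sq^2 .
\]
Let $\tilde\nu$ be the average of $\nu_\ell$ over $e^{-2/\sigma}<\ell<e^{-1/\sigma}$ with respect to $\sigma\ell^{\sigma-1}d\ell$. This measure has mass $e^{-1}-e^{-2}$. Since $\int_{|x-\bar x|}^\infty\sigma\ell^{\sigma-m-3}d\ell\le CK$, the lemma follows from Jensen's inequality and \eqref{Tq}.
\end{proof}

\begin{lem}\label{poinc}
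For $\sigma^7\le\ell\le1$ we have $\int_{B_4}D_\ell\,d\mu\le C\Lambda(\ell+\ell^2/\sigma)$.
\end{lem}

\begin{proof}
Let $\theta_\ell(x)=\ell^{-m}\int_{B_\ell(x)}|\nu-\bar\nu|\,d\bar\mu$. By Lemma \ref{flat},
\begin{equation}\label{theta}
D_\ell\le C\sum_{j\ge0}\theta_{2^{-j}\ell},\qquad\theta_\ell\le C\bigl(T_{2\ell}+\sqrt{T_{2\ell}}\bigr).
\end{equation}
The terms with radius below $\sigma^{10}$ add up to at most $C\sigma^9(1+q^2)$. So it suffices to prove the stated bound for $\theta_\ell$, when $\sigma^{10}\le\ell\le1$.

We claim that for every $x\in\Sigma$ there is a vector $V$ with
\begin{equation}\label{P1}
\int_{B_{3\ell}(x)}|\tilde\nu-V|\,d\mu\le C\ell\int_{B_{10\ell}(x)}|\nabla\tilde\nu|\,d\mu+C\ell^mT_{10\ell}(x).
\end{equation}
Take coordinates with $x=0$ and $\nu(x)=e_n$. Let $\mathcal C$ be the cylinder $\{|y|<3\ell,\ |x_n|<6\ell\}$, where $y\in\R^m$. Let $\beta(x_n)$ be a cutoff in $(-6\ell,6\ell)$, equal to $1$ on $[-3\ell,3\ell]$. For $|y|<3\ell$, let $F(y)$ be the sum of $\beta\,\tilde\nu\sgn\nu_n$ over the points of $\Sigma$ above $y$. By the area formula and \eqref{curl}, for $j\le m$ and test functions $\zeta(y)$,
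\[
\int F\,\partial_j\zeta\,dy=\int\zeta\bigl[\tilde\nu\,\nu_j\beta'-\beta(\nu_n\partial_j-\nu_j\partial_n)\tilde\nu\bigr]d\mu .
\]
By Lemma \ref{flat}(b), the total variation of $F$ is at most $C\int_{\mathcal C}|\nabla\tilde\nu|\,d\mu+C\ell^{m-1}T_{10\ell}$.

The sign of $\nu_n$ alternates along vertical lines. So on a line that meets $\Sigma\cap\mathcal C$ more than once, at least a third of the intersections have $\nu_n<0$. Therefore, outside a subset of $\Sigma\cap\mathcal C$ of area $C\ell^mT_{10\ell}$, each point has $\nu_n>\frac12$ and is alone on its line. At such points of $B_{3\ell}$ we have $F=\tilde\nu$. The Poincar\'e inequality for $F$ now gives \eqref{P1}, after projecting the mean of $F$ onto the closed unit ball.

At points where $T_{4\ell}>c$, \eqref{theta} gives $\theta_\ell\le CT_{4\ell}$. Among the other points of $\Sigma\cap B_4$ choose a maximal $\ell$-separated family $\{x_i\}$. Both $\mu(B_\ell(x_i))$ and $\mu(B_{2\ell}(x_i))$ are comparable to $\ell^m$. Hence $\int_{B_\ell(x_i)}\theta_\ell\le C\int_{B_{2\ell}(x_i)}|\nu-V|$ for every $V$. Apply \eqref{P1} at a point of $B_\ell(x_i)$ where $T_{10\ell}$ does not exceed its average, and sum over $i$:
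\[
\int_{B_4}\theta_\ell\,d\mu\le C\int_{B_{20}}\bigl(\ell|\nabla\tilde\nu|+|\nu-\tilde\nu|+T_{10\ell}\bigr)d\mu .
\]
We conclude by \eqref{Tq} and Lemmas \ref{energy} and \ref{tilde}.
\end{proof}

\section{A smooth and almost minimal approximation}\label{s4}

Set $\rho=\sigma^2$, $\varphi_\rho=\rho^{-n}\varphi(\cdot/\rho)$ and $U=\varphi_\rho*u$. We first show that $\Sigma$ is almost stationary for the classical area.

\begin{prop}\label{stat}
If $X\in C^2_c(B_3;\R^n)$ and $|X|+\rho|\nabla X|+\rho^2|\nabla^2X|\le1$, then
\[
\Bigl|\int\dv_\Sigma X\,d\mu\Bigr|\le C\sqrt\sigma\,\Lambda .
\]
\end{prop}

\begin{proof}
Let $\lambda=\sigma^6$. Let $\Gamma(z)$ be $\sigma|z|^{2-n-s}$ multiplied by a standard radial cutoff, equal to $1$ in $B_{\lambda/2}$ and supported in $B_\lambda$. For $x\in\Sigma$ define
\[
W(x)=\int\Delta\Gamma(x-\bar x)\,(\bar u-\bar u_x)\,d\bar x .
\]
For $0<|x-\bar x|<\lambda/2$ we have $\Delta\Gamma=s(n+s-2)K$. So the first equation in \eqref{EL} gives $|W|\le C\sigma\int_{\lambda/2}^\infty\ell^{-1-s}D_\ell\,d\ell$. Use Lemma \ref{poinc} for $\ell\le\sqrt\sigma$, and $D_\ell\le C$ for larger $\ell$. This yields
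\begin{equation}\label{W}
\int_{B_4}|W|\,d\mu\le C\sigma\Lambda\bigl(\log(1/\sigma)+\sigma^{-1/2}\bigr)\le C\sqrt\sigma\,\Lambda .
\end{equation}

We claim that, with $\Gamma$ and $\nabla\Gamma$ evaluated at $z=x-\bar x$,
\begin{equation}\label{fv}
\int(X\cdot\nu)W\,d\mu=\iint\Bigl[\tfrac12(\nu\cdot\bar\nu)(X-\bar X)\cdot\nabla\Gamma+\Gamma\bigl((\nu\cdot\bar\nu)\dv X-\nu\cdot\partial_{\bar\nu}X\bigr)\Bigr]d\mu\,d\bar\mu .
\end{equation}
For a smooth radial kernel with compact support, $W=\int\nabla\Gamma\cdot\bar\nu\,d\bar\mu$. Then \eqref{fv} follows by applying \eqref{curl} to $\Gamma(\cdot-\bar x)X_i$ with the vectors $e_i$ and $\bar\nu$, summing over $i$, and symmetrizing. For our kernel, cut off a small ball around the origin and use dominated convergence. On the left this is justified by $D_\ell\le C\sigma^{-1/2}\ell^{(1+s)/2}q$, and on the right by \eqref{Lambda}.

Fix $x\in\Sigma\cap B_4$. In the inner integral of \eqref{fv}, replace $\bar\nu$ by $\nu$ and $X-\bar X$ by $\partial_zX(x)$. By Cauchy--Schwarz and \eqref{Lambda}, the error is at most
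\[
C\int_{B_\lambda(x)}|z|^2\bigl(\rho^{-1}|\nu-\bar\nu|+\rho^{-2}|z|\bigr)K\,d\bar\mu\le C\lambda\rho^{-2}(1+q).
\]
The new integrand is $F(z)=\frac12\partial_zX(x)\cdot\nabla\Gamma(z)+\Gamma(z)\dv_\Sigma X(x)$. It satisfies $|F|+|z||\nabla F|\le C\rho^{-1}\sigma|z|^{\sigma-m}$. Apply Lemma \ref{flat}(b) to its dyadic pieces. This replaces $\mu$ by the area measure of the tangent plane, with an error at most $C\lambda\rho^{-1}(1+q^2)$. Integrating by parts in that plane,
\[
\int_{\nu^\perp}F=\tfrac12\dv_\Sigma X(x)\int_{\R^m}\Gamma,\qquad\text{where}\quad\int_{\R^m}\Gamma\ge c\lambda^\sigma\ge c .
\]
The errors integrate to at most $C\sigma^2\Lambda$, and \eqref{W} finishes the proof.
\end{proof}

Next we move to a scale at which $E$ is nearly conical. This changes neither $\Lambda$ nor the hypotheses.

\begin{lem}\label{cone}
If $\Lambda$ exceeds a dimensional constant, then after a translation and a dilation of $E$,
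\[
\mu(B_{1/4})\ge c\Lambda,\qquad\int_{B_2}|p\cdot\nabla U(p)|\,dp\le C\rho\Lambda .
\]
\end{lem}

\begin{proof}
Let $\hat u(\cdot,t)=P_t*u$, where $P_t(z)=c_{n,s}t^s(t^2+|z|^2)^{-(n+s)/2}$ has integral one. Let
\[
\Phi(r)=r^{s-n}\int_{B_r^+}t^{1-s}|\nabla\hat u|^2,
\]
where $B_r^+$ is the upper half-ball in $\R^{n+1}$ centred at the origin. For stationary sets, the monotonicity formula \cite{CRS,MSW} states that
\[
\Phi(r_2)-\Phi(r_1)=2\int_{B_{r_2}^+\setminus B_{r_1}^+}t^{1-s}\,\frac{|(x,t)\cdot\nabla\hat u|^2}{|(x,t)|^{n+2-s}} .
\]
We claim that
\begin{equation}\label{Phi}
c\,r^{-m}\mu(B_r)-C\sigma\Lambda\le\sigma\Phi(2r)\le C\bigl(1+r^{-m}\mu(B_{4r})\bigr).
\end{equation}
By scaling, take $r=1$. We have $\|u(\cdot-z)-u\|_{L^2(B_2)}^2\le C|z|(1+\mu(B_4))$. The kernel $\nabla_{z,t}P_t$ has mean zero and is bounded by $Ct^{s-1}(t+|z|)^{-n-s}$. So Minkowski's inequality gives $\|\nabla\hat u(\cdot,t)\|_{L^2(B_2)}^2\le C(1+\mu(B_4))/t$, and the upper bound follows.

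For the lower bound let $G=\Sigma\cap B_1\cap\{q^2\le1/\sigma\}$. Then $\mu(G)\ge\mu(B_1)-C\sigma\Lambda$. Let $x\in G$ and $t\le\sigma^3$. By Lemma \ref{flat} and \eqref{Tq}, $\mu(B_{2t}(x))\le Ct^m$, and $\hat u(\cdot,t)$ is uniformly close to $P_t*u_x$ in $B_t(x)$. Hence $\int_{B_t(x)}|\nabla\hat u(\cdot,t)|^2\ge ct^{n-2}$. A covering gives $\int_{B_{3/2}}|\nabla\hat u(\cdot,t)|^2\ge c\mu(G)/t$. Since $\sigma\int_0^{\sigma^3}t^{\sigma-1}dt\ge c$, this proves \eqref{Phi}.

Translate $E$ so that $\mu(B_{r_0})\ge\frac12\Lambda r_0^m$ for some $r_0$. Monotonicity and \eqref{Phi} give $\mu(B_r)\ge c\Lambda r^m$ for all large $r$, and they show that $\Phi$ is bounded. By \eqref{Lambda}, a sequence of blow-downs of $E$ converges in $L^1_{\rm loc}$. The limit is a cone, because its extension has zero radial derivative. Along this sequence $\varphi_\rho*(x\cdot\nabla u)\to0$ locally uniformly. Finally,
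\[
|p\cdot\nabla U-\varphi_\rho*(x\cdot\nabla u)|\le\rho\,\varphi_\rho*\mu,
\]
so any blow-down far enough along the sequence has the required properties.
\end{proof}

From now on we assume the conclusion of Lemma \ref{cone}. Where $\nabla U\ne0$, let $N=\nabla U/|\nabla U|$, and let $A$ and $H$ be the second fundamental form and the mean curvature of the level set of $U$. Put
\[
\langle f\rangle(p)=\rho^{-m}\int_{B_\rho(p)}f\,d\mu,\qquad M=\langle1+q^2\rangle .
\]
Call $p$ \emph{good} if $M(p)\le\sigma^{-5/2}$, and \emph{bad} otherwise. All the errors will be collected in the function
\[
b=\sqrt\sigma\,M+|H|+|p\cdot N|+|A|\one_{\rm bad}.
\]
Note that $\rho^{-1}\one_{\rm bad}\le\sqrt\sigma M\le b$.

\begin{lem}\label{smooth}
There is a regular value $t\in(-\frac14,\frac14)$ of $U$ such that $S=\{U=t\}\cap B_2$ has the following properties.
\begin{enumerate}
\item[(a)] $\int_Sb\le C\sqrt\sigma\Lambda$, and $\cH^m(S)\le C\int_SM\le C\Lambda$.
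\item[(b)] At a good point $p\in S$, for a dimensional constant $c_1>0$ and all unit $\xi\perp N(p)$,
\[
|\nabla U|\ge\frac{2c_1}\rho,\quad\langle1\rangle\le C,\quad\langle|\nu-N(p)|^2\rangle\le C\sigma^3M,\quad|A(\xi,\cdot)|\le C\langle q_\xi\rangle+Cb .
\]
In particular $|A|\le C\sqrt M+Cb$ on all of $S$.
\item[(c)] If $G\subset S$ consists of good points and $f\ge0$, then $\int_G\langle f\rangle\le C\int_{G+B_\rho}f\,d\mu$.
\item[(d)] If $G\subset\Sigma\cap B_{7/4}$, then $\mu(G\cap\{q\le1/\sigma\})\le C\cH^m(G^*)$. Here $G^*$ is the set of $p\in S$ such that $|p-x|<2\rho$ and $|N(p)-\nu(x)|\le C\sqrt\sigma$ for some $x\in G$. In particular $\cH^m(S\cap B_{1/2})\ge c\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $|\nabla^jU|\le C\rho^{-j}$ for $j=1,2$. For $x\in\Sigma$ let $U_x=\varphi_\rho*u_x$. By Lemma \ref{flat}(a) and \eqref{Tq},
\begin{equation}\label{close}
|U-U_x|+\rho|\nabla U-\nabla U_x|\le C\sqrt{T_{8\rho}(x)}\le C\sigma^{3/2}q(x)\quad\text{in }B_{2\rho}(x).
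\end{equation}
Moreover $\nabla U_x$ is a multiple of $\nu(x)$, of length at least $c/\rho$ wherever $|U_x|\le\frac13$.

Let $|U(p)|<\frac14$. The relative isoperimetric inequality gives $\langle1\rangle(p)\ge c$. So $M(p)\ge c$, and $q(x)^2\le CM(p)$ for some $x\in\Sigma\cap B_\rho(p)$. If $p$ is good, the right side of \eqref{close} is at most $C\sigma^{1/4}$. The first three bounds in (b) then follow from \eqref{close} and Lemma \ref{flat}(c).

Fix such a good point, write $N=N(p)$, and let $\zeta(x)=\varphi_\rho(p-x)$. For unit vectors $\xi,\xi'\perp N$,
\[
|\nabla U|\,A(\xi,\xi')=\partial_\xi\partial_{\xi'}U(p)=-\int(\xi\cdot\nu)\,\partial_{\xi'}\zeta\,d\mu .
\]
Replace $\partial_{\xi'}$ by $(\nu\cdot N)\partial_{\xi'}-(\nu\cdot\xi')\partial_N$. The error is at most $C\rho^{-2}\langle|\nu-N|^2\rangle\le C\rho^{-1}\sigma M$. Then replace $\xi\cdot\nu$ by $\xi\cdot\tilde\nu$ and integrate by parts with \eqref{curl}. Lemma \ref{tilde} gives $|A(\xi,\xi')|\le C\langle q_\xi\rangle+C\sigma M$, which proves (b).

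Let $\nu^\top=\nu-(\nu\cdot N)N$. The same formula gives $|\nabla U|H=-\int\nu^\top\cdot\nabla\zeta\,d\mu$. Also
\[
N\cdot\nabla^\Sigma\zeta=-\nu^\top\cdot\nabla\zeta+O(|\nu-N|^2|\nabla\zeta|).
\]
Thus $|\nabla U||H|\le|\mathbf h(p)|+C\rho^{-1}\sigma M$ at good points, where $\mathbf h(p)=\int\nabla^\Sigma\zeta\,d\mu$. For $|Y|\le1$ supported in $B_2$ we have $\int\mathbf h\cdot Y=\int\dv_\Sigma(\varphi_\rho*Y)\,d\mu$. So Proposition \ref{stat} gives $\int_{B_2}|\mathbf h|\le C\sqrt\sigma\Lambda$.

At bad points, $|\nabla U||A|\le C\rho^{-2}\le C\rho^{-1}\sqrt\sigma M$. Since $\int_{B_2}M\,dp\le C\rho\Lambda$, Lemma \ref{cone} now yields
\[
\int_{B_2\cap\{|U|<1/4\}}b\,|\nabla U|\,dp\le C\sqrt\sigma\Lambda .
\]
The coarea formula and Sard's theorem give a level satisfying (a).

Within distance $c\rho$ of a good point, $S$ lies on a $1$-Lipschitz graph. So the good part of $S$ has area at most $C\rho^m$ in any ball of radius $\rho$, and (c) follows from Fubini's theorem.

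Finally, let $x\in\Sigma\cap B_{7/4}$ with $q(x)\le1/\sigma$. Then $\mu(B_{4\rho}(x))\le C\rho^m$. By \eqref{close}, $S\cap B_{2\rho}(x)$ has area at least $c\rho^m$, and $|N-\nu(x)|\le C\sqrt\sigma$ on it. A maximal $4\rho$-separated family of such points of $G$ gives the first claim in (d). The second follows from Lemma \ref{cone}, since
\begin{equation}\label{cheb}
\mu(B_2\cap\{q>1/\sigma\})\le C\sigma^2\Lambda .\qedhere
\end{equation}
\end{proof}

\section{Removing the necks}\label{s5}

We measure the distance between the lines spanned by two unit vectors by $|e\wedge e'|$. The first lemma concerns arbitrary embedded hypersurfaces. It is important that no bound on the area is assumed.

\begin{lem}\label{parallel}
For $\eps\in(0,1)$ there are $L_\eps,C_\eps,c_\eps>0$ with the following property. If $S$ is a smooth hypersurface properly embedded in $B_{L_\eps r}$, then there is a unit vector $e$ such that
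\[
\cH^m\bigl(S\cap B_r\cap\{|N\wedge e|>\eps\}\bigr)\le C_\eps\,r\int_{S\cap\{|A|\ge c_\eps/r\}}|A| .
\]
\end{lem}

\begin{proof}
Take $r=1$, $\theta=\eps/100$, $L=1/\theta$ and $L_\eps=20L$. Let $\beta$ be the integral on the right. Cover the set of lines by finitely many caps $\{|N\wedge e|<\theta\}$. Let $\mathcal A(e)$ be the area of the part of $S\cap B_1$ whose normal lies in the cap centred at $e$. Let $e_1$ be a centre that maximizes $\mathcal A$. It suffices to show that
\[
\min\{\mathcal A(e_1),\mathcal A(e_2)\}\le C_\eps\beta\qquad\text{whenever }|e_1\wedge e_2|\ge50\theta .
\]

Let $\Pi={\rm span}(e_1,e_2)$. For $i=1,2$, let $\xi_i\in\Pi$ be a unit vector orthogonal to $e_i$, and write the points of $e_i^\perp$ as $t\xi_i+y$ with $y\in\Pi^\perp$. The set $S_i=S\cap\{|N\wedge e_i|<2\theta\}$ is locally a graph over $e_i^\perp$, with slope at most $3\theta$.

Fix $y\in\Pi^\perp\cap B_1$. Let $p\in S\cap B_1$ satisfy $|N(p)\wedge e_i|<\theta$, and let $t_0\xi_i+y_0$ be its projection. Starting from $p$, try to lift to $S_i$ the segment from $t_0\xi_i+y_0$ to $t_0\xi_i+y$, and then the segment $[-L,L]\xi_i+y$. A successful lift contains an arc
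\[
\{y+t\xi_i+f_i(t)e_i:|t|\le L\},\qquad|f_i(t)|\le2+3\theta|t| .
\]
Two such arcs, for $i=1$ and $i=2$, must intersect. Indeed, on the boundary of $[-L,L]^2$ we have $|t_1\xi_1-t_2\xi_2|\ge50>|f_1(t_1)|+|f_2(t_2)|$, so a degree argument applies. But $S_1\cap S_2=\emptyset$. Hence, for one value of $i$ depending on $y$, all the lifts fail.

Along a lift that fails, the normal turns by at least $\theta$, and the length is at most $10L$. Taking $c_\eps=\theta/(20L)$, the integral of $|A|\one_{\{|A|\ge c_\eps\}}$ along it is at least $\theta/2$. Let $\mathcal B_i(t,y)$ be the sum of $|A|\one_{\{|A|\ge c_\eps\}}$ over the points of $S_i$ above $t\xi_i+y$, so that $\int\mathcal B_i\le\beta$. Distinct points above $t_0\xi_i+y_0$ have disjoint lifts. Therefore
\[
\min_i\mathcal A(e_i)\le C_\eps\sum_{i=1}^2\int_{|t_0|,|y_0|<1}\Bigl[\int_0^1\mathcal B_i\bigl(t_0,y_0+\lambda(y-y_0)\bigr)d\lambda+\int_{-L}^L\mathcal B_i(t,y)\,dt\Bigr]dt_0\,dy_0 .
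\]
Average over $y$. In the first term, integrate first in $y_0$ if $\lambda\le\frac12$ and first in $y$ otherwise. The result is at most $C_\eps\beta$.
\end{proof}

We return to $\Sigma$. Given a unit vector $e$ and $\eps\in(0,1)$, let $P$ be the projection onto $e^\perp$, and put
\[
g=|P\nu|=|\nu\wedge e|,\qquad h=(g-\eps)_+,\qquad\mathcal R=\int\Bigl(\bar g-\frac{P\nu}{g}\cdot P\bar\nu\Bigr)K\,d\bar\mu\ge0 .
\]
The function $\mathcal R$ is used only where $h>0$. It measures how fast the direction of $P\nu$ rotates.

\begin{lem}\label{tilt}
For concentric balls and $r\le1$,
\[
\int_{B_{4r}}h\mathcal R\,d\mu\le C(\eps+\sigma^2)\int_{B_{5r}}q^2\,d\mu+Cr^{-2}\mu\bigl(B_{5r}\cap\{g>\eps\}\bigr).
\]
\end{lem}

\begin{proof}
Where $h>0$ we have $\bar h-h\ge\bar g-g$. So the second equation in \eqref{EL} gives
\[
\int(\bar h-h)K\,d\bar\mu\ge\mathcal R-\tfrac12q^2g=\mathcal R-\tfrac12q^2h-\tfrac\eps2q^2 .
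\]
Let $\eta$ be Lipschitz with compact support in $\Sigma$. Use $\phi=h\eta$ in \eqref{stab}, together with
\[
(h\eta-\bar h\bar\eta)^2=(h-\bar h)(h\eta^2-\bar h\bar\eta^2)+h\bar h(\eta-\bar\eta)^2 .
\]
We obtain
\[
2\int h\mathcal R\,\eta^2d\mu\le\eps\int hq^2\eta^2d\mu+\iint h\bar h(\eta-\bar\eta)^2K .
\]
To justify this, carry out the computation with $K\one_{\{|x-\bar x|>\delta\}}$. The principal value in \eqref{EL} converges locally uniformly on $\Sigma$, and the truncated $\mathcal R$ increases as $\delta\downarrow0$.

Now take $\eta=\eta_0\zeta_j$, with $\zeta_j$ as in \eqref{cap} and $\eta_0$ a cutoff between $B_{4r}$ and $B_{5r}$. In the limit the last term is at most $Cr^{-2}\int_{B_{5r}\cap\{g>\eps\}}I_r\,d\mu$, and Lemma \ref{energy} finishes the proof.
\end{proof}

Let $\vartheta(t)=\min\{1,(t-1)_+\}$.

\begin{prop}\label{noneck}
Let $\tau\in(0,\frac1{10})$. If $\sigma$ is small depending on $n$ and $\tau$, there are $r\in[c_\tau,\frac1{100}]$ and a locally Lipschitz function $w_0:S\to[0,1]$ such that, in $S\cap B_{3/2}$:
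\begin{enumerate}
\item[(a)] if $w_0(p)>0$, then $|\nabla U(p)|\ge c_1/\rho$;
\item[(b)] if $w_0(p),w_0(p')>0$ and $|p-p'|\le r$, then $|N(p)\wedge N(p')|\le\tau/10$;
\item[(c)] $\cH^m(\{w_0<1\})\le\tau\Lambda$;
\item[(d)] $|\nabla w_0|\le a_0+C_\tau b$ for a function $a_0\ge0$ with $\int_Sa_0^2\le\tau\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\delta=\tau/40$, and let $\eps\le\delta/4$ be a small number to be chosen depending on $\tau$.

\emph{Step 1: choice of the scale.} For small dyadic $r$, let $\{x_\alpha\}$ be a maximal $r$-separated subset of $B_{3/2}$, and write $B^\alpha_t=B_t(x_\alpha)$. Apply Lemma \ref{parallel} in each $B^\alpha_{6r}$, with $\eps/2$ in place of $\eps$. Since $|A|\le C\sqrt M+Cb$, we obtain unit vectors $e_\alpha$ with
\[
r^{-2}\sum_\alpha\cH^m\bigl(S\cap B^\alpha_{6r}\cap\{|N\wedge e_\alpha|>\eps/2\}\bigr)\le\frac{C_\eps}r\int_S\Bigl(\sqrt M\,\one_{\{\sqrt M\ge c_\eps/r\}}+b\Bigr).
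\]
The sum over all dyadic $r$ of $r^{-1}\sqrt M\one_{\{\sqrt M\ge c_\eps/r\}}$ is at most $C_\eps M$. Recall that $\int_SM\le C\Lambda$ and $\int_Sb\le C\sqrt\sigma\Lambda$. So, if $\sigma$ is small, among sufficiently many consecutive dyadic values there is one, bounded below in terms of $n$ and $\eps$, for which
\begin{equation}\label{small}
\sum_\alpha\cH^m\bigl(S\cap B^\alpha_{6r}\cap\{|N\wedge e_\alpha|>\eps/2\}\bigr)\le\eps r^2\Lambda .
\end{equation}
Fix this $r$. Let $g_\alpha,h_\alpha,\mathcal R_\alpha$ correspond to $e_\alpha$. For small $\sigma$, Lemma \ref{smooth}(d) and \eqref{cheb} give $\sum_\alpha\mu(B^\alpha_{5r}\cap\{g_\alpha>\eps\})\le C\eps r^2\Lambda$. By Lemmas \ref{tilt} and \ref{energy},
\begin{equation}\label{rot}
\sum_\alpha\int_{B^\alpha_{4r}}h_\alpha\mathcal R_\alpha\,d\mu\le C\eps\Lambda .
\end{equation}

\emph{Step 2: the curvature of the tilted part.} Let $G_\alpha=S\cap B^\alpha_{3r}\cap\{|N\wedge e_\alpha|>\delta\}$. We claim that at good points $p\in G_\alpha$,
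\begin{equation}\label{kato}
|A|\le C_\tau\langle h_\alpha\mathcal R_\alpha\rangle^{1/2}+C_\tau b .
\end{equation}
Drop the index $\alpha$, write $N=N(p)$, and let $\xi$ be a unit vector orthogonal to both $N$ and $e$. Let $x\in\Sigma\cap B_\rho(p)$.

If $|\nu(x)-N|\ge\delta/2$, then $q_\xi\le q\le2|\nu-N|q/\delta$. Otherwise $g\ge\delta/2$ and $h\ge\delta/4$ at $x$. In this case let $V=P\nu/g$ and $\xi'=\xi-(\xi\cdot V)V$. Then $|\xi-\xi'|=|\xi\cdot\nu|/g\le2|\nu-N|/\delta$. Since $\xi'$ is orthogonal to $e$, $V$ and $\nu$,
\[
|\xi'\cdot(\nu-\bar\nu)|^2\le\bar g^2-(V\cdot P\bar\nu)^2\le2(\bar g-V\cdot P\bar\nu).
\]
In both cases $q_\xi\le C_\tau(\sqrt{h\mathcal R}+|\nu-N|q)$. By Lemma \ref{smooth}(b), $\langle|\nu-N|q\rangle\le C\sigma^{3/2}M\le Cb$. So $|A(\xi,\cdot)|$ is bounded by the right side of \eqref{kato}. These vectors $\xi$ span a hyperplane of $N^\perp$. The one remaining entry of $A$ is controlled by the others and by $|H|\le b$. This proves \eqref{kato}.

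\emph{Step 3: the cutoff.} Let $\eta_\alpha$ be a cutoff between $B^\alpha_{2r}$ and $B^\alpha_{3r}$. Let $w_0$ be the minimum of $\vartheta(\rho|\nabla U|/c_1)$ and of all the functions
\[
1-\min\bigl\{\eta_\alpha,\ \vartheta(|N\wedge e_\alpha|/\delta)\bigr\}.
\]
Property (a) is clear. If $w_0>0$ at a point of $B^\alpha_{2r}$, then $|N\wedge e_\alpha|\le2\delta$ there, and this gives (b). At good points outside the sets $G_\alpha$ we have $w_0=1$, so (c) follows from \eqref{small} and Lemma \ref{smooth}(a). Finally, almost everywhere,
\[
|\nabla w_0|\le C\rho^{-1}\one_{\rm bad}+C\sum_\alpha\one_{G_\alpha}\bigl(r^{-1}+|A|/\delta\bigr).
\]
By \eqref{kato}, this is at most $a_0+C_\tau b$, where
\[
a_0=C_\tau\sum_\alpha\one_{G_\alpha}\bigl(r^{-1}+\one_{\rm good}\langle h_\alpha\mathcal R_\alpha\rangle^{1/2}\bigr).
\]
The sets $G_\alpha$ have bounded overlap. So \eqref{small}, \eqref{rot} and Lemma \ref{smooth}(c) give $\int_Sa_0^2\le C_\tau\eps\Lambda$. Choose $\eps$ with $C_\tau\eps\le\tau$.
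\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

We use three parameters: $\tau\in(0,\frac1{10})$, $L\ge1$, and an integer $J\ge10$. They will be chosen in this order, depending only on $n$, and $\sigma$ is small depending on all three. Let $r$ and $w_0$ be given by Proposition \ref{noneck}. Put $k=L\sqrt\sigma\le r/4$ and
\[
f(v)=\Bigl(\frac1{v+k}-\frac1{r+k}\Bigr)_+,\qquad\eta(p)=(1-|p|^2)_+^2 .
\]

\emph{Step 1: a vector field built from pairs of sheets.} Fix a unit vector $e$. On $S$ let $\psi=|N\cdot e|$ and $w=w_0\,\vartheta(\psi/\tau)$. For $y\in e^\perp$, list in increasing order the points $p_i=y+g_ie$ of $S\cap B_{3/2}$ at which $w>0$. Subscripts denote evaluation at these points. Near $p_i$ the hypersurface is the graph of a smooth function $g_i(y)$. Its upward normal is $N_i=(-F_i,\psi_i)$, where
\[
F_i=\frac{\nabla g_i}{\sqrt{1+|\nabla g_i|^2}},\qquad|\dv F_i|=|H_i|\le b_i .
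\]
For $i<j$ define
\[
v=g_j-g_i,\qquad n_{ij}=\sum_{l=i}^jw_l^2,\qquad W=w_iw_j\,(1-n_{ij}/J)_+ ,
\]
and consider the vector field on $e^\perp$
\[
Y=\sum_{i<j}W^2\,\eta(p_i)\,f(v)\,(F_j-F_i).
\]
Only pairs with $p_i\in B_1$, $v<r$ and $n_{ij}<J$ contribute, and all sums over pairs below are restricted to these. The field $Y$ is Lipschitz with compact support. Indeed, the support of $w$ is transversal to $e$, so near any $y$ it lies on finitely many graphs. These graphs keep their order because $S$ is embedded. Hence $\int\dv Y=0$.

Fix a contributing pair and let $d=|N_i-N_j|$. All the points $p_l$ with $i\le l\le j$ have $\psi_l\ge\tau$. By Proposition \ref{noneck}(b), their upward normals are within $\tau/5$ of each other. In particular the numbers $\psi_l$ agree up to a factor $2$. A direct computation gives
\[
\mathcal B:=\nabla v\cdot(F_j-F_i)=\frac{d^2}2\Bigl(\frac1{\psi_i}+\frac1{\psi_j}\Bigr),\qquad\text{so}\qquad\frac{d^2}{2\psi_i}\le\mathcal B\le\tau .
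\]
The lift of $F_j-F_i$ to the tangent plane of $S$ at $p_l$ is
\[
V_l=N_i-N_j-\frac{(N_i-N_j)\cdot N_l}{\psi_l}\,e .
\]
Since $N_i-N_j$ is orthogonal to $N_i+N_j$, we have $|V_l|\le2d$.

\emph{Step 2: the divergence of $Y$.} Each pair contributes four terms.

(i) Differentiating $f(v)$ gives $-W^2\eta\,\mathcal B\,(v+k)^{-2}$.

(ii) Differentiating $F_j-F_i$ gives at most $W^2(b_i+b_j)/k$.

(iii) Differentiating $\eta(p_i)$ gives $-4W^2\sqrt\eta\,f(v)\,p_i\cdot V_i$. Since $p_j=p_i+ve$,
\[
p_i\cdot V_i=v\psi_j+p_i\cdot N_i-p_j\cdot N_j-\frac{d^2}{2\psi_i}\,p_i\cdot e\ \ge\ v\psi_j-b_i-b_j-\mathcal B .
\]
This is where we use that $S$ is almost a cone. By Young's inequality and $\mathcal B\le\tau$, the term is at most
\[
-4W^2\sqrt\eta\,\psi_jvf(v)+\frac{4W^2(b_i+b_j)}k+\frac{W^2\eta\,\mathcal B}{2(v+k)^2}+C\tau W^2 .
\]

(iv) To differentiate $W^2$, write $|\nabla w|\le a+C_\tau b$, where
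\[
a=a_0+C\tau^{-1}\sqrt M\,\one_{\{\psi\le2\tau\}} .
\]
For a function $\phi\ge0$ on $S$ let
\[
G(\phi)=w_j\phi_i+w_i\phi_j+\frac{2w_iw_j}J\sum_{l=i}^jw_l\phi_l .
\]
Then $|\nabla W\cdot(F_j-F_i)|\le2d\,G(|\nabla w|)$. So the term is at most
\[
\frac{W^2\eta\,\mathcal B}{2(v+k)^2}+C\psi_i\,G(a)^2+\frac{C_\tau}k\,W\,G(b).
\]

The terms containing $\mathcal B$ add up to zero. To sum the others, note that $n_{ij}<J$ implies
\[
\sum_jw_j^2\le J\ \text{ for fixed }i,\qquad\sum_iw_i^2\le J\ \text{ for fixed }j,\qquad\sum_{i\le l\le j}w_i^2w_j^2\le J^2\ \text{ for fixed }l .
\]
Also $(\sum_{l=i}^jw_la_l)^2\le J\sum_{l=i}^ja_l^2$. Hence
\[
\dv Y\le-4\sum_{i<j}W^2\sqrt\eta\,\psi_jvf(v)+CJ\sum_l\Bigl(\tau+\psi_la_l^2+\frac{C_\tau}k\,b_l\Bigr).
\]
We integrate in $y$, using $dy=\psi\,d\cH^m$, and then average over $e$. Denote this average by $\mathbb E$. At each point of $S$, the directions with $\psi\le2\tau$ have measure at most $C\tau$. Therefore $\mathbb E(\psi^2a^2)\le2a_0^2+C\tau M$. By Lemma \ref{smooth}(a) and Proposition \ref{noneck}(d),
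\begin{equation}\label{upper}
\mathcal M:=\mathbb E\int\sum_{i<j}W^2\sqrt\eta\,\psi_j\,vf(v)\,dy\le J\Lambda\Bigl(C\tau+\frac{C_\tau}L\Bigr).
\end{equation}

\emph{Step 3: few pairs are very close.} We claim that
\begin{equation}\label{near}
\mathbb E\int\#\{i<j:\ p_i\in B_{1/2},\ v\le k\}\,dy\le C\tau^{-4}L^2\Lambda .
\end{equation}
At each $p_l$ we have $|\partial_eU|\ge c_1\tau/\rho$, while $|\nabla^2U|\le C\rho^{-2}$ everywhere. So on a segment of length $c\tau\rho$ centred at $p_l$, the function $U$ is strictly monotone and varies by at least $c\tau^2$. These segments can be taken disjoint.

Let $\mathcal N(p)$ be the number of points of $\Sigma$ on the segment $[p-2ke,p+2ke]$. The variation of $U$ on this segment is at most $\varphi_\rho*\mathcal N(p)$. So at most $C\tau^{-2}\varphi_\rho*\mathcal N(p)$ of the points $p_l$ lie on $[p-ke,p+ke]$. A pair with $v\le k$ lies on the latter segment for all $p$ in an interval of length $k$. By Jensen's inequality, the left side of \eqref{near} is at most
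\[
C\tau^{-4}k^{-1}\,\mathbb E\int_{B_1}\mathcal N^2\,dp .
\]
The sign of $\nu\cdot e$ alternates along almost every line. Thus $\mathcal N^2\le\mathcal N+4\mathcal N'$, where $\mathcal N'$ counts the pairs of points on the segment with opposite signs. For such a pair, $|\nu\cdot e||\bar\nu\cdot e|\le|\nu-\bar\nu|^2$. Applying the area formula to the parallel projection and then to the radial one, and using \eqref{Tq},
\[
\mathbb E\int_{B_1}\mathcal N^2\,dp\le Ck\int_{B_2}(1+T_{4k})\,d\mu\le Ck\,(1+k^2/\sigma)\Lambda .
\]
This proves \eqref{near}.

\emph{Step 4: a lower bound for $\mathcal M$.} Consider the points $p_i\in B_{1/2}$ with $w_0(p_i)=1$ and $\psi_i\ge\frac12$. They have $w_i=1$. If $\tau$ is small, Lemma \ref{smooth}(d) and Proposition \ref{noneck}(c) show that their number, integrated in $y$ and averaged in $e$, is at least $c\Lambda$.

Call such a point \emph{sparse} if the sum of $w_j^2$ over $0<g_j-g_i\le r/4$ is less than $J$. An interval of length $r/4$ contains at most $J$ sparse points, so each line contains at most $CJ/r$ of them.

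Let $p_i$ be one of the points considered which is not sparse. The indices $j>i$ with $n_{ij}\le J/2$ have $v\le r/4$, and their weights $w_j^2$ add up to at least $J/2-2$. For them $W^2\ge w_j^2/4$, $\psi_j\ge\frac14$ and $\sqrt\eta\ge\frac34$. Moreover $vf(v)\ge\frac14$ unless $v<k$. Together with \eqref{near}, this gives
\begin{equation}\label{lower}
\mathcal M\ge cJ\Lambda-\frac{CJ^2}r-C\tau^{-4}L^2\Lambda .
\end{equation}

\emph{Step 5: conclusion.} Let $c$ be the constant in \eqref{lower}. Choose $\tau$, and then $L$, so that the right side of \eqref{upper} is at most $cJ\Lambda/4$. Then choose $J$ so that the last term in \eqref{lower} is at most $cJ\Lambda/4$. Comparing the two inequalities,
\[
\Lambda\le\frac{CJ}r\le\frac{CJ}{c_\tau}.
\]
The right side depends only on $n$. This bound holds whenever $\sigma$ is below a dimensional threshold and $\Lambda$ is large enough for Lemma \ref{cone} to apply. For larger $\sigma$ we have \eqref{Lambda}. Theorem \ref{main} is proved.\qed

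\begin{proof}[Proof of Corollary \ref{cor}]
The bound for $P_{s,B_R}(E)$ follows from Theorem \ref{main} and \eqref{interp} by scaling. The uniform area bound gives compactness in $L^1_{\rm loc}$ and as varifolds. For a fixed $X\in C^2_c(\R^n;\R^n)$, Proposition \ref{stat}, rescaled, bounds the first variation of $\partial E_j$ along $X$ by $C_X\sqrt{1-s_j}$. So the limit varifold is stationary.
\end{proof}

\end{document}
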